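# Generalized Hadamard matrices exist over every finite nilpotent group

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that a generalized Hadamard matrix can exist only over a group of prime-power order. We disprove this conjecture. Every nontrivial finite nilpotent group, in particular $\mathbb Z_6$, admits a generalized Hadamard matrix. More generally, the class of groups admitting such a matrix is closed under central extensions.

## 1. Introduction

Let $G$ be a nontrivial finite group. An $n\times n$ matrix $M$ with $n>1$ and entries in $G$ is a *generalized Hadamard matrix* if, for any two distinct rows $x,x'$, the $n$ quotients $M(x,y)M(x',y)^{-1}$ contain every element of $G$ equally often. For cyclic groups of composite order this is much stronger than being a Butson matrix, because the rows must be orthogonal under every nontrivial character.

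**Previous results.** The classical constructions of Butson [2], Drake [7] and Jungnickel [10] are over elementary abelian groups. Labelling the members of a spread gives examples over any $p$-group. No example was known over any other group; see [4, p. 303] and [8, §2]. For other groups there are non-square difference matrices [8, 10] and nonexistence results for particular orders [3, 7]; see also [1] for $\mathbb Z_6$. Hiramine [9] records the following conjecture as well known, and Kido [13] calls it the largest problem of the subject.

> **Conjecture.** If there is a generalized Hadamard matrix over $G$, then $G$ is a $p$-group.

**New results.** The conjecture is false.

**Theorem 1.** *Every nontrivial finite nilpotent group admits a generalized Hadamard matrix.*

Groups of prime order are covered by the multiplication table of $\mathbb F_p$. So Theorem 1 follows by induction from the next result.

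**Theorem 2.** *Let $P$ be a central subgroup of prime order of a finite group $H$. If $H/P$ is nontrivial and admits a generalized Hadamard matrix, then so does $H$.*

Given such a matrix over $\mathbb Z_h$, join $(x,g)$ to $(y,g+M(x,y))$ for all rows $x$, columns $y$ and $g\in\mathbb Z_h$. This standard construction [10] gives the following.

**Corollary.** *For every integer $h\ge2$ there is a symmetric transversal design with classes of size $h$. Equivalently, some $K_{n,n}$ has a distance-regular antipodal $h$-fold cover of diameter four.*

**Method.** We start from the mechanism by which Wang, Fu, Wei and Yang [15] connect vectorial dual-bent functions, bent partitions and Hadamard matrices, and which goes back to Dillon's partial spreads [5]. At each frequency, all cells of the partition but one have the same character sum. A balanced labelling of the cells cancels the common value and leaves a single label.

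A bent partition always has prime-power depth [16, 17], so we use the mechanism only locally. It yields partially defined functions with values in an arbitrary group, which we call tiles (§3). In §§4–5 we assemble tiles into a Hadamard matrix over $H/P$ whose rows are constant on affine subspaces with prescribed statistics. In §6 we partition the frequency space into sets that split into affine subspaces with the same statistics. In §7 we use this match to lift the matrix to $H$.

We also borrow Kharaghani's rank-one blocks [12], a recursion in the style of Turyn [14], and Diţă's twisted Kronecker product [6]. The only deep result used is the following case of a theorem of Keevash [11, Theorem 3.3].

**Theorem K.** *Let $\Phi$ be a $w$-regular bipartite graph with $v$ vertices on each side. If $N$ is sufficiently large, $w\mid N$ and $vw\mid N^2$, then the edges of $K_{N,N}$ can be partitioned into copies of $\Phi$ that respect the two sides.*

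## 2. Conventions

All groups, fields and vector spaces other than complex ones are finite. Probability distributions and nonnegative combinations have rational coefficients. We write $[n]=\{1,\dots,n\}$.

For a nontrivial group $G$ let $\mathcal R_G=\mathbb C[G]/\mathbb C\sum_{g\in G}g$, with the conjugate-linear involution $g^*=g^{-1}$. This is the product of the matrix algebras of the nontrivial irreducible unitary representations of $G$. The set $G\cup\{0\}$ embeds in it.

A *matrix over $G$* has entries in $G\cup\{0\}$, and is *full* if no entry is zero. Products of matrices are computed in $\mathcal R_G$. A square matrix $W$ over $G$ is a *weighing matrix* of weight $w>0$ if $WW^*=wI$. Then also $W^*W=wI$, and each row and column has $w$ nonzero entries. The full weighing matrices of order greater than one are exactly the generalized Hadamard matrices. We call them simply *Hadamard*.

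Kronecker products are defined by $(A\otimes B)((x,u),(y,v))=A(x,y)B(u,v)$. The rule
$$(A\otimes B)(A'\otimes B')^*=AA'^*\otimes BB'^*$$
holds whenever $BB'^*$ has scalar entries. Hence the set $\mathcal O(G)$ of orders of Hadamard matrices over $G$ is closed under multiplication. When it is nonempty, let $\Gamma(G)$ be the multiplicative group of quotients of its elements.

**Lemma 2.1.** *Let $B$ be a Hadamard matrix over $G$ of order $N$. Let $W$ be a weighing matrix over $G$ divided into $N\times N$ blocks, each with exactly one nonzero entry. Then $(I\otimes B)W(I\otimes B)$ is Hadamard.*

*Proof.* If a block of $W$ has the entry $g$ in position $(i,i')$, the corresponding block of the product has entries $B(a,i)\,g\,B(i',b)\in G$. So the product is full. It is a product of scalar multiples of unitary matrices. ∎

## 3. Tiles

Fix a group $G$ of order $h\ge2$. Every vector space carries a nondegenerate symmetric bilinear form $u\cdot x$ over its prime field, and direct products are orthogonal.

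Let $X$ be a vector space of characteristic $\ell$. For $T:X\to G\cup\{0\}$ put
$$\widehat T(u)=\sum_{x\in X}T(x)e^{2\pi i\,u\cdot x/\ell}\in\mathcal R_G .$$
We call $T$ a *tile* if there are $\sigma_T>0$ and a nonempty set $S_T\subseteq X$, its *spectrum*, such that $\widehat T(u)\widehat T(u)^*$ equals $\sigma_T$ on $S_T$ and $0$ elsewhere. Then $\widehat T$ vanishes outside $S_T$.

Translates of $T$ are tiles with the same spectrum and the same $\sigma$. The function $(T\otimes T')(x,x')=T(x)T'(x')$ is a tile with spectrum $S_T\times S_{T'}$ and constant $\sigma_T\sigma_{T'}$.

We identify $T$ with the matrix $(T(x-y))_{x,y}=\sum_u\widehat T(u)\Pi_u$. Here the $\Pi_u$ are the complex orthogonal projections onto the additive characters. Thus $TT^*=\sigma_T\sum_{u\in S_T}\Pi_u$, and $TT'^*=0$ if the spectra are disjoint. The diagonal entries give
$$|\operatorname{supp}T|=\sigma_T|S_T|/|X|. \tag{1}$$

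A family of tiles is a *mosaic* if their supports partition $X$. It is a *spectral partition* if their spectra partition $X$. For a spectral partition $(T_j)$ and square matrices $Y_j$ of a common order,
$$Y_jY_j^*=\frac{w}{\sigma_{T_j}}I\ \text{ for all }j\quad\Longrightarrow\quad\Big(\sum_jY_j\otimes T_j\Big)\Big(\sum_jY_j\otimes T_j\Big)^*=wI. \tag{2}$$

**Subspace tiles.** For a subspace $U\le X$, let $[U]$ be the function equal to $1\in G$ on $U^\perp$ and to $0$ elsewhere. It is a tile with spectrum $U$ and $\sigma=|U^\perp|^2$. Its distinct translates form a mosaic.

**Pencil tiles.** Let $X$ be an $\mathbb F_Q$-space. Let $L_1,\dots,L_a$ be distinct one-dimensional subspaces of a two-dimensional subspace $E$, where $a$ is a positive multiple of $h$. Let $g_1,\dots,g_a$ contain each element of $G$ equally often, and put
$$T=\sum_i g_i[L_i].$$
Any two of the $L_i^\perp$ meet exactly in $E^\perp$, where $T=\sum_i g_i=0$. So $T$ takes values in $G\cup\{0\}$. Its transform is $(|X|/Q)g_i$ on $L_i\setminus\{0\}$ and zero elsewhere. Hence $T$ is a tile with spectrum $\bigcup_iL_i\setminus\{0\}$ and $\sigma=(|X|/Q)^2$. This is the local form of the mechanism of [15].

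**Lemma 3.1.** *Let $Q$ be a prime power with $h\mid Q(Q-1)$, sufficiently large in terms of $h$. Then the points of $PG(h,Q)$ other than any given point can be partitioned into at most $Q^{h-1}(1+O_h(1/Q))$ collinear sets whose sizes are divisible by $h$.*

*Proof.* Call a collinear set *good* if its size is divisible by $h$.

*Claim.* If $Y\subseteq\mathbb F_Q^2$ contains $h+1$ complete columns $C_0,\dots,C_h$, then $Y$ splits into at most $Q+h+1$ good sets and a collinear remainder of fewer than $h$ points.

From row $i$ we delete $c_i\in[h]$ points lying in these columns, where $c_i$ is chosen so that the rest of the row is good. Reserve $h$ rows for each $j\in[h]$. In a row reserved for $j$, delete $c_i-1$ points outside $C_0\cup C_j$, and one more point from either $C_0$ or $C_j$. These last choices can make the deleted subset of each of $C_1,\dots,C_h$ good. The deleted subset of $C_0$ splits into a good set and a remainder. This proves the claim.

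We show by induction on $d$ that $PG(d,Q)$ splits into good sets and a collinear remainder of fewer than $h$ points. This is clear for $d=1$. Write $PG(d,Q)=PG(d-1,Q)\sqcup\mathbb F_Q^d$. Choose coordinates so that the previous remainder lies on the line at infinity of the plane $\pi=0\times\mathbb F_Q^2$.

The set $\mathbb F_Q^d\setminus\pi$ is a disjoint union of $Q(Q^{d-2}-1)/(Q-1)$ sets of the form $\mathbb F_Q^*a\times\{b\}\times\mathbb F_Q$. Each is a plane minus a column and has size $Q(Q-1)$, so the claim partitions it with no remainder. Next, join each point of the previous remainder to $h-1$ points of $\pi$, forming disjoint good sets. This uses fewer than $h^2$ points of $\pi$, so the claim applies to the rest of $\pi$. This completes the induction.

For $d=h$ the number of points is congruent to $1+hQ\equiv1\pmod h$. So the remainder is one point, which can be prescribed by transitivity. The claim was used $Q^{h-2}(1+O_h(1/Q))$ times, which gives the bound. ∎

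Call such a $Q$ *suitable*. Every prime has a suitable power, and powers of suitable numbers are suitable. Each nonempty good set gives a pencil tile.

## 4. Orders of Hadamard matrices

In this section we assume $\mathcal O(G)\ne\emptyset$.

**Lemma 4.1.** *Let $n\in\mathcal O(G)$ and let $c$ be a positive integer. There is $f\ge1$ such that $c^fn^j\in\mathcal O(G)$ for all large $j$. In particular, $c$ divides an element of $\mathcal O(G)$, and $c^f\in\Gamma(G)$.*

*Proof.* By multiplicativity we may assume that $c$ is prime. Let $Q$ be a suitable power of $c$. By Lemma 3.1, $\mathbb F_Q^{h+1}$ has a spectral partition $(T_i)$ consisting of one subspace tile and some pencil tiles, all with $\sigma=w:=Q^{2h}$.

Let $k$ be a power of $n$ that is at least the number of tiles. Let $\Sigma_i$ be distinct cyclic shift matrices of order $k$. By (2), $W=\sum_i\Sigma_i\otimes T_i$ is a weighing matrix of weight $w$ and order $v=kQ^{h+1}$.

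Let $r$ be a large power of $n$, so that $v\mid wr$. By Theorem K, $K_{wr,wr}$ decomposes into copies of the bipartite support graph of $W$. Each vertex lies in exactly $r$ copies. Take the direct sum of one matrix $W$ for each copy, and group its rows and columns by vertex. Every $r\times r$ block then has exactly one nonzero entry. Lemma 2.1 gives $wr^2\in\mathcal O(G)$. ∎

The *mass vector* of a mosaic is the formal sum $\sum_T\frac{|\operatorname{supp}T|}{|X|}\,T$. The mass vector of a spectral partition is $\sum_T\frac{|S_T|}{|X|}\,T$. In these formal sums we identify tiles that are translates of one another. Both sums have total mass one.

**Lemma 4.2 (patching).** *Suppose a list of $c$ mosaics and a list of $c$ spectral partitions of $X$ have the same sum of mass vectors. Suppose $\sigma_T/|X|\in\Gamma(G)$ for all their tiles. Then there is a Hadamard matrix over $G$ with column set $X\times Z$ and the following properties.*

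1. *$|Z|$ depends only on $G$, $c$ and the set of numbers $\sigma_T/|X|$.*
2. *Each row and each $z\in Z$ determine one of the $c$ mosaics and a vector $x\in X$. For every tile $T$ of that mosaic there are $g,g'\in G$ such that the row has the entry $gT(x-y)g'$ at $(y,z)$ whenever $T(x-y)\neq0$.*
3. *For fixed $z$, all $c|X|$ pairs (mosaic, $x$) occur for equally many rows.*

*Proof.* List the tiles of all the mosaics as $T_j$, where $T_j$ belongs to mosaic $\gamma(j)$. Put $\rho_j=\sigma_{T_j}/(c|X|)$. By Lemma 4.1, choose $N\in\mathcal O(G)$ such that $c\mid N$ and all $N\rho_j$ are integers. Repeat each spectral partition $N/c$ times, and number the resulting list by $[N]$.

By (1) and the equality of masses, a translation class $\tau$ of tiles occurs in exactly $\sum_{T_j\in\tau}N\rho_j$ members of this list. Sharing these members out among the $T_j\in\tau$, we obtain sets $I_j\subseteq[N]$ of size $N\rho_j$ such that $(T_j:i\in I_j)$ is a spectral partition for every $i\in[N]$.

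All quotients $|I_j|/|I_{j'}|$ lie in $\Gamma(G)$. Clearing denominators gives an integer $N_1$ with $N_1/|I_j|\in\mathcal O(G)$ for every $j$. Let $C_j$ be a Hadamard matrix of order $N_1/|I_j|$. Let $\Sigma_\gamma$ be the cyclic shifts of order $c$, and let $\Sigma_{j,i}$, for $i\in I_j$, be those of order $|I_j|$. Define
$$W_i=\sum_{j:\,i\in I_j}\Sigma_{\gamma(j)}\otimes(\Sigma_{j,i}\otimes C_j)\otimes T_j .$$

Over all pairs $(i,j)$, the supports of the summands partition the positions of a square matrix of order $cN_1|X|$. By (2), each $W_i$ is a weighing matrix of weight $cN_1|X|/N$. So Lemma 2.1 applies to $\bigoplus_iW_i$, with $i$ as the index inside a block. The resulting Hadamard matrix has order $cNN_1|X|$, which gives (1) of the lemma. The first tensor factor selects the mosaic, and $x$ is the row index in the last factor. This gives the other two properties. ∎

**Lemma 4.3.** *Let $P$ have prime order $p$. For every integer $m\ge2$ there are $c,f\geq1$ with $c\,m^{fl}\in\mathcal O(P)$ for all $l\ge2$.*

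*Proof.* By multiplicativity, and since $p\in\mathcal O(P)$, we may assume that $m$ is a prime other than $p$. Choose a power $Q>1$ of $m$ with $Q\equiv1\pmod p$ and $Q\in\Gamma(P)$. Let $\chi:\mathbb F_Q^*\to P$ be a surjective homomorphism, extended by $\chi(0)=0$. By the absolute value of Gauss sums, $\chi$ is a tile with spectrum $\mathbb F_Q^*$ and $\sigma=Q$. Define functions $T^{(l)}_{ab}$ on $\mathbb F_Q^l$, for $a,b\in\{1,2\}$, by
$$T^{(1)}=\begin{pmatrix}\chi&[\mathbb F_Q]\\ [0]&0\end{pmatrix},\qquad T^{(l)}_{ab}=\sum_{e=1}^2T^{(1)}_{ae}\otimes T^{(l-1)}_{eb}.$$

Ignore the zero entry of $T^{(1)}$. By induction, each row of $T^{(l)}$ is a mosaic, each column is a spectral partition, and $T^{(l)}_{ab}$ has $\sigma=Q^{l+a-b}$. Indeed, the two summands have disjoint supports because of their first factors, disjoint spectra because of their second factors, and the same $\sigma$.

Take row $a$ with multiplicity $Q^{2-a}$ and column $b$ with multiplicity $Q^{2-b}$. By equation (1), the sums of the mass vectors agree. Lemma 4.2 gives a Hadamard matrix of order $|Z|Q^l$, with $|Z|$ independent of $l$. ∎

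**Corollary 4.4.** *Let $P$ have prime order $p$, let $m\in\mathcal O(G)$ and let $a\ge0$. There is $n\in\mathcal O(G)$ with $p^a\mid n$ and $mn/p^a\in\mathcal O(P)$.*

*Proof.* Choose $N_0\in\mathcal O(G)$ divisible by $p$, and put $N=mN_0$. By Lemma 4.3, there are $c,f$ with $c(N/p)^{fl}\in\mathcal O(P)$ for all $l\ge2$. By Lemma 4.1, there is $e$ with $c^eN^j\in\mathcal O(G)$ for all large $j$. For large $l$ take $n=c^eN^{efl-1}N_0$. Then
$$mn/p^a=\big(c(N/p)^{fl}\big)^e\,p^{efl-a}\in\mathcal O(P).\qquad∎$$

## 5. Hadamard matrices that are constant on cells

Fix a prime $p$ and a group $G$ of order $h$ with $\mathcal O(G)\ne\emptyset$. Fix a suitable power $q$ of $p$ that lies in $\Gamma(G)$. From now on all vector spaces have characteristic $p$.

A *law* on $V$ is a probability distribution on the $\mathbb F_p$-subspaces of $V$. We write $\delta_U$ for a point mass. We write $m\otimes m'$ for the law of $U\times U'$ with $U,U'$ independent, and extend this notation bilinearly. If $D$ is a vector space over a field $\mathbb E$, let $\Lambda_D$ be the law of $\mathbb Et$, where $t$ is uniform in $D$. The value $t=0$ is included.

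Let $O$ be an auxiliary space. A *labelled tile* on $V\times O$ is a tile $T$ together with a subspace $U\le V$, its *label*, such that $S_T\subseteq U\times O$. A product of labelled tiles has the product label. Let $\mathcal M$ and $\mathcal S$ be the sets of nonnegative combinations of mass vectors of labelled mosaics and of labelled spectral partitions, respectively.

**Substitution rule.** Suppose that $\sum a_TT\in\mathcal M$, and that for each $T$ we have $\beta_T\in\mathcal M$ of total mass one on a second space. Then $\sum a_T\,T\otimes\beta_T$ and $\sum a_T\,\beta_T\otimes T$ lie in $\mathcal M$. The same holds for $\mathcal S$. This is clear for single families of tiles, and follows in general by taking combinations.

**Definition.** A law $m$ on $V$ is *realizable* if there are a space $O$ and $\mu\in\mathcal S$ on $V\times O$ such that:

- the tiles with label $U$ have total mass $m(U)$, for every $U$;
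- $\mu=m(0)\Theta+\mu'$ with $\mu'\in\mathcal M$, where $\Theta=[0\times O]$ has label $0$;
- $|V\times O|$ and all $\sigma_T$ are powers of $q$.

Since $\Theta\in\mathcal M$, such a $\mu$ lies in $\mathcal M\cap\mathcal S$. The law $\delta_0$ on the zero space is realizable, with $O=0$.

A *cell of type $U$* in a set $V\times Z$ is a subset of the form $(x+U^\perp)\times\{z\}$.

**Lemma 5.1.** *Let $m$ be a realizable law on $V$, and let $P$ have order $p$. There is a Hadamard matrix $B$ over $G$ with column set $R=V\times Z$, where $|R|\in\mathcal O(P)$, and there is a partition $\pi_d$ of $R$ into cells for each row $d$, such that:*

- *row $d$ is constant on every cell of $\pi_d$;*
- *each cell of type $U$ belongs to exactly $m(U)|R|$ of the partitions $\pi_d$.*

*Proof.* Write $\mu$ as an average over $c$ mosaics and also over $c$ spectral partitions. Apply Lemma 4.2, and absorb $O$ into $Z$. By Fourier inversion, a tile with label $U$ is constant on the cosets of $U^\perp\times0$. So property 2 of Lemma 4.2 gives the partitions $\pi_d$. By property 3, the cell containing a fixed column has type $U$ in a fraction $m(U)$ of the rows.

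Both conclusions persist under a Kronecker product with any Hadamard matrix. By Corollary 4.4 we can therefore arrange that $|R|\in\mathcal O(P)$. ∎

In the next lemma it is important that the field is chosen before $D$.

**Lemma 5.2.** *Let $m$ be a realizable law on $V$, and let $\varepsilon$ be rational with $0<\varepsilon<m(0)$. There are arbitrarily large fields $\mathbb E$ such that, for every nonzero $\mathbb E$-space $D$, the law*
$$(m-\varepsilon\delta_0)\otimes\Lambda_D+\varepsilon\,\delta_{0\times D}$$
*on $V\times D$ is realizable.*

*Proof.* Let $Q$ be a large power of $q$, let $\mathbb E=\mathbb F_{Q^h}$, and put $D^+=D\times\mathbb F_Q$. For each one-dimensional $\mathbb E$-subspace $L\le D$, apply Lemma 3.1 to $L\times\mathbb F_Q$. This gives pencil tiles on $D^+$ whose spectra partition $(L\setminus\{0\})\times\mathbb F_Q$. Label them $L$.

Together with $\Theta'=[0\times\mathbb F_Q]$, labelled $0$, all these tiles form a spectral partition. Its mass vector is
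$$\nu=\nu'+|D|^{-1}\Theta',$$
where $\nu'$ collects the pencil tiles. The labels in $\nu$ have law $\Lambda_D$.

Let $\Delta=[D^+]$, labelled $D$. Its support is a single point, and it forms a spectral partition by itself. Complete each pencil tile to a mosaic using translates of $\Delta$. Add the mass vectors of these mosaics, each with coefficient $Q/|D|$. By equation (1), the sum is $\nu'+\eta\Delta$ for some $\eta\ge0$. Its total mass is at most
$$\frac Q{|D|}\cdot\frac{|D|-1}{Q^h-1}\cdot Q^{h-1}(1+O_h(1/Q))=(1-|D|^{-1})(1+O_h(1/Q)).$$
Since $\nu'$ has mass $1-|D|^{-1}$, we get $\eta=O_h(1/Q)$, uniformly in $D$. Take $Q$ so large that $\eta\le\varepsilon$ for all $D$. Since $\Delta\in\mathcal M$, we then have
$$(1-\varepsilon)\nu'+\varepsilon\Delta\in\mathcal M. \tag{3}$$

Let $\mu=m(0)\Theta+\mu'$ realize $m$. We claim that
$$\tilde\mu=(\mu-\varepsilon\Theta)\otimes\nu+\varepsilon\,\Theta\otimes\Delta$$
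realizes the new law, with auxiliary space $O\times\mathbb F_Q$. Its labels have the required law, and all sizes and constants $\sigma$ are powers of $q$.

Apply the substitution rule to $\mu$, taking $\beta_\Theta=(1-\varepsilon/m(0))\nu+(\varepsilon/m(0))\Delta$ and $\beta_T=\nu$ otherwise. This shows that $\tilde\mu\in\mathcal S$.

The part of $\tilde\mu$ with label zero is a multiple of $\Theta\otimes\Theta'$, as required. The remaining part is
$$\big((\mu-\varepsilon\Theta)\otimes\nu'+\varepsilon\,\Theta\otimes\Delta\big)+|D|^{-1}\mu'\otimes\Theta'.$$
The last term lies in $\mathcal M$. So does the bracket: apply the substitution rule to (3), using $\Theta$ for $\Delta$ and $(\mu-\varepsilon\Theta)/(1-\varepsilon)$ for the pencil tiles. ∎

## 6. A partition with a realizable law

A nonempty set $C\subseteq V$ *admits* the law $m$ if there is a random partition of $C$ into affine subspaces in which, for every $U$, the expected fraction of $C$ covered by cosets of $U$ is $m(U)$. The laws admitted by $C$ form a convex set containing $\delta_0$. A disjoint union admits the size-weighted average of laws of its parts. A product admits the product of laws of its factors.

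**Lemma 6.1.** *Let $\mathbb E$ be a field with at least three elements, and let $\eta>0$. Some $\mathbb E$-space $D$ can be partitioned into sets of size at most $\eta|D|$, each admitting $\Lambda_D$.*

*Proof.* Say that $C$ *attains* a distribution $\nu$ on vectors if it admits the law of $\mathbb Et$, where $t$ has distribution $\nu$. Write $\mathsf u(Y)$ for the uniform distribution on $Y$. We use three observations.

(a) A coset of an $\mathbb E$-subspace $U$ attains every distribution on $U$. Choose $t$, and split the coset into cosets of $\mathbb Et$.

(b) If $C$ and $C'$ attain $\nu$ and $\nu'$, then $C\times C'$ attains $\nu\times\nu'$. Take independent partitions, and apply (a) to each product of parts.

(c) If $C$ attains $\nu$, it attains every distribution that is at most $\nu$ on the nonzero vectors. Break lines into points with suitable probabilities.

By (b), applied to Cartesian powers, it is enough to partition some $D$ into two nonempty sets that both attain $\mathsf u(D)$.

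*Step 1: almost all directions.* Let $\mathbb K$ be an extension of $\mathbb E$. Let $A=\mathbb K(\vartheta)$ have degree $|\mathbb K|$ over $\mathbb K$, with trace $\operatorname{Tr}:A\to\mathbb K$. Partition $\mathbb K\times A$ into $|\mathbb K|$ equal *classes* according to the value of
$$\varphi(i,x)=\operatorname{Tr}\frac{x}{i+\vartheta}.$$
The sets $L_a=\{(i,(i+\vartheta)a):i\in\mathbb K\}$, for $a\in A$, partition $\mathbb K\times A$. Each $L_a$ is a coset of $\mathbb K(1,a)$ on which $\varphi=\operatorname{Tr}a$.

The elements $1/(i+\vartheta)$ are linearly independent over $\mathbb K$, since a relation would give a nonzero polynomial of degree less than $|\mathbb K|$ vanishing at $\vartheta$. So some $c\in A$ satisfies $\varphi(i,c)=1$ for all $i$. For each $b\in\mathbb K$, the class $\varphi=s$ is therefore partitioned by the sets $L_a+(0,bc)$ with $\operatorname{Tr}a=s-b$. Taking $b$ uniform and using (a), we see that every class attains
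$$\mathsf v:=\mathsf u(\mathbb K^*\times A).$$

*Step 2: disjoint sets containing all directions.* Let $J_0$ be the space of functions $\mathbb E^3\to\mathbb E$, with arguments $(i_0,i_1,i_2)$. Choose distinct $\gamma_0,\gamma_1,\gamma_2\in\mathbb E$. Let $C_k$ consist of the functions that are identically $\gamma_k$ on some plane $i_k=\text{constant}$. Planes for different $k$ meet, so $C_0,C_1,C_2$ are disjoint.

For any $t\in J_0$, the function $z=\gamma_k-i_kt$ satisfies $z+\mathbb Et\subseteq C_k$, because $z+\lambda t$ equals $\gamma_k$ on the plane $i_k=\lambda$. It follows that in $J=J_0^{\,l}$, the set $C_k^{\,l}$ contains a coset of $\mathbb Et$ for every $t\in J$.

*Step 3: a list of colourings.* We show that for large $l$ there is a list of maps $f_j:J\to\{0,1\}$ with the following properties for $k=0,1$:

- $f_j=k$ on $C_k^{\,l}$;
- $f_j^{-1}(k)$ attains a distribution $\nu_{jk}$, and the average of the $\nu_{jk}$ over $j$, weighted by $|f_j^{-1}(k)|$, is $\mathsf u(J\setminus\{0\})$.

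For each one-dimensional $L\le J_0$, fix a coset of $L$ inside $C_2$. The list is indexed by all tuples $(L_1,\dots,L_l,b)$, where the $L_i$ are one-dimensional subspaces and $b\in\{0,1\}$. Call $x\in J$ *free* if some $x_i$ lies in the fixed coset of $L_i$. Give free points the colour $b$. Give any other point the colour $1$ if $x_1\in C_1$, and $0$ otherwise. The first property holds.

Fix $k$. For $S\subseteq[l]$, let $\mathsf u_S$ be uniform on the vectors whose set of nonzero coordinates is $S$. The free points form a union of cosets of $L_1\times\dots\times L_l$, and their number does not depend on the $L_i$. So by (a), on average over the list, the free points of colour $k$ attain any mixture of the $\mathsf u_S$.

The other points of colour $k$ form a union of cosets of $0\times L_2\times\dots\times L_l$, and their number does not depend on $L_2,\dots,L_l$. On average they attain $\mathsf u(\{t\ne0:t_1=0\})$. Their share of colour $k$ tends to zero as $l\to\infty$, because the density of points that are not free is $(1-|\mathbb E|/|J_0|)^l$.

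Under $\mathsf u(J\setminus\{0\})$, the event $t_1=0$ has probability tending to $1/|J_0|$. So for large $l$ the free points can supply the remaining mass. This gives the second property. Fix such an $l$.

*Step 4: all directions.* Let $D=J\times\mathbb K\times A$, with $\mathbb K$ large. Distribute the classes of Step 1 as evenly as possible among the indices $j$. Let $A_j$ be the union of the classes given to $j$, and put
$$D_k=\bigcup_jf_j^{-1}(k)\times A_j\qquad(k=0,1).$$
By (b), $D_k$ attains $\nu\times\mathsf v$, where $\nu\to\mathsf u(J\setminus\{0\})$ as $|\mathbb K|\to\infty$. Applying (c) in the first factor, it also attains $\nu'\times\mathsf v$ for every distribution $\nu'$ with $\nu'\le\nu$ on $J\setminus\{0\}$.

It remains to supply the vectors $t=(t',0,a)$, which form a fraction $1/|\mathbb K|$ of $D$. By Step 2, $D_k$ contains a set $(z+\mathbb Et')\times\mathbb K\times A$. This set is a fraction $\phi_t\ge1/|J|$ of $D_k$, and the rest of $D_k$ is a union of sets $\{\text{point}\}\times\text{class}$. So $D_k$ attains
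$$\phi_t\delta_t+(1-\phi_t)(\delta_0\times\mathsf v).$$

Give this distribution the coefficient $1/(\phi_t|D|)$. The sum $\theta$ of these coefficients is at most $|J|/|\mathbb K|$. Adding $(1-\theta)(\nu'\times\mathsf v)$ yields exactly $\mathsf u(D)$ if
$$(1-\theta)\nu'=(1-|\mathbb K|^{-1})\,\mathsf u(J)-(\theta-|\mathbb K|^{-1})\,\delta_0 .$$
This $\nu'$ has total mass one and tends to $\mathsf u(J)$ as $|\mathbb K|\to\infty$. Since $1/|J|<1/(|J|-1)$, for large $\mathbb K$ it is a distribution with $\nu'\le\nu$ on $J\setminus\{0\}$. Thus $D_0$ and $D_1$ both attain $\mathsf u(D)$. ∎

**Proposition 6.2.** *There are a space $V$, a realizable law $m$ on $V$, and a partition of $V$ into $p$ sets of equal size that all admit $m$.*

*Proof.* We apply Lemma 5.2 three times.

Start from the zero space, with $\varepsilon=1/2$ and $D=\mathbb E_1$. This gives a realizable law $\alpha\delta_0+(1-\alpha)\delta_{\mathbb E_1}$, where $\alpha=1/(2|\mathbb E_1|)$. Next take $\varepsilon=\alpha/2$ and $D=\mathbb E_2^2$, with $\mathbb E_2$ large. On $J=\mathbb E_1\times\mathbb E_2^2$ we get the realizable law
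$$m_2=\big(\tfrac\alpha2\delta_0+(1-\alpha)\delta_{\mathbb E_1}\big)\otimes\Lambda_{\mathbb E_2^2}+\tfrac\alpha2\,\delta_{0\times\mathbb E_2^2}.$$

Fix $c=(1,e)\in J$ with $e\ne0$. Call a map $f:J\to\mathbb F_p$ *anchored* if its fibres have equal size and $f(kc)=k$ for all $k\in\mathbb F_p$. If $c\notin U$, there is an anchored linear map vanishing on $U$, and its fibres admit $\delta_U$.

The only subspace in the support of $m_2$ that contains $c$ is $U^*=\mathbb E_1\times\mathbb E_2e$. Put $U^\circ=0\times\mathbb E_2e$, and note that $m_2(U^\circ)\ge\frac\alpha2m_2(U^*)$. Choose a subspace $U'$ containing $U^*$ with index $p$. On $U'$ take a linear map that vanishes on $U^\circ$ and sends $c$ to $1$. Share the other $|\mathbb E_2|-p$ cosets of $U^*$ equally among the $p$ values. This defines an anchored map whose fibres admit
$$(1-\tau)\delta_{U^*}+\tau\delta_{U^\circ},\qquad\tau=p/|\mathbb E_2|.$$

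Take $\mathbb E_2$ so large that $\tau/(1-\tau)\le\alpha/2$. Then $m_2$ is a convex combination
$$m_2=a_0\delta_0+\sum_{j\ge1}a_jm^{(j)},\qquad a_0=m_2(0)>0,$$
where each $a_j>0$ and each $m^{(j)}$ is admitted by all fibres of an anchored map $f_j$.

Put $\theta=a_0/2$ and $\varepsilon=\theta p/|J|$. Let $\mathbb E_3$ be a field given by Lemma 5.2 for $m_2$ and $\varepsilon$. We have $\sum_{j\ge1}a_j<1-\theta$. So, by grouping sufficiently small sets from Lemma 6.1, we can partition an $\mathbb E_3$-space $D$ into sets $D_j$, $j\ge1$, that admit $\Lambda_D$ and satisfy $(1-\theta)|D_j|\ge a_j|D|$. Let
$$V=J\times D,\qquad V_k=\bigcup_{j\geq1}f_j^{-1}(k)\times D_j\quad(k\in\mathbb F_p).$$
The sets $V_k$ have equal size.

Use a suitable mixture of $m^{(j)}$ and $\delta_0$ on each $f_j^{-1}(k)$. This shows that $V_k$ admits
$$\frac{m_2-\theta\delta_0}{1-\theta}\otimes\Lambda_D .$$
Also, $V_k$ contains $\{kc\}\times D$, and the rest of $V_k$ is a union of sets $\{\text{point}\}\times D_j$. So $V_k$ admits
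$$\frac p{|J|}\,\delta_{0\times D}+\Big(1-\frac p{|J|}\Big)\delta_0\otimes\Lambda_D .$$
Mixing these two laws with coefficients $1-\theta$ and $\theta$ gives $m=(m_2-\varepsilon\delta_0)\otimes\Lambda_D+\varepsilon\delta_{0\times D}$. This law is realizable by Lemma 5.2. ∎

## 7. Proof of Theorem 2

Let $P=\langle\omega\rangle$ be central of prime order $p$ in $H$. Put $G=H/P$, and assume $\mathcal O(G)\ne\emptyset$. Fix coset representatives for $P$, with $1$ representing $P$. Use them to regard matrices over $G$ as matrices over $H$.

The characters of $P$ give a decomposition
$$\mathcal R_H=\mathcal R_G\times\prod_{\psi\ne1}\mathcal R_\psi ,$$
where each $a\in P$ becomes the scalar $\psi(a)$ in $\mathcal R_\psi$. Call a full square matrix over $H$ *$P$-orthogonal* if its distinct rows are orthogonal in every $\mathcal R_\psi$ with $\psi\neq1$. Thus a matrix is Hadamard over $H$ if and only if it is $P$-orthogonal and its reduction modulo $P$ is Hadamard over $G$. All sums in this section are taken in an arbitrary $\mathcal R_\psi$ with $\psi\ne1$.

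**Definition.** An *$(a,b)$-comb* is a $P$-orthogonal matrix $F$ with rows $(k,d,z)\in[a]\times R\times[b]$ and columns $(x,s)\in R\times[ab]$, for some set $R$, satisfying two conditions.

**(C1)** There is a Hadamard matrix $B$ over $G$ such that $F(k,d,z;x,s)\equiv B(d,x)\pmod P$.

**(C2)** For any two rows with $k\ne\bar k$, every $s$ and every $g\in H$,
$$\sum_{x\in R}F(k,d,z;x,s)\,g\,F(\bar k,\bar d,\bar z;x,s)^{-1}=0 .$$

We call $k$ the *colour* of the row. We first construct a comb, then make its two parameters equal, and finally combine it with its adjoint.

**Lemma 7.1.** *There is a $(p,n/p)$-comb for some $n\in\mathcal O(G)\cap\mathcal O(P)$.*

*Proof.* Take $V$, $m$ and the $p$ colour classes from Proposition 6.2. Take $B$, $R=V\times Z$ and the partitions $\pi_d$ from Lemma 5.1.

By Lemma 4.1 and Corollary 4.4, there is $n\in\mathcal O(G)$ such that $r=n/|V|$ lies in $\mathcal O(P)$ and is divisible by any prescribed integer. Then $n\in\mathcal O(P)$ as well. Choose $r$ divisible by $p|R|$ and by the denominators in the random partitions of the colour classes.

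We then have partitions $\mathcal T_1,\dots,\mathcal T_r$ of $V$ into monochromatic affine subspaces. For every $U$ and $k$, the cosets of $U$ of colour $k$ in these partitions have total size $m(U)n/p$.

The columns of the comb are the pairs $(x,s)$ with $x=(v,\zeta)\in R$ and $s=(\iota,w)\in[r]\times V$. Let $A$ be a Hadamard matrix over $P$ of order $r$.

Let $C$ be a cell of type $U$. A *sheet* over $C$ is a triple $(i,u+U,\xi+U^\perp)$ with $u+U\in\mathcal T_i$ and $\xi\in V$. Fix a representative of every coset. The colour of the sheet is the colour of $u+U$. The sheet defines the $P$-valued function
$$\omega^{u\cdot v+\xi\cdot w}A(i,\iota)\qquad\text{on }C\times[r]\times V.$$
Cut this function according to the coset of $U$ containing $w$, and extend each part by zero. This gives $|V|/|U|=|C|$ *pieces*, each with support of size $|U^\perp|\,r\,|U|=n$. The pieces have two orthogonality properties.

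(i) If $u+U$ and $u'+U'$ are disjoint, the corresponding pieces are orthogonal even for fixed $s$. Indeed, their cells meet either in the empty set or in a coset of $(U+U')^\perp$, and $u-u'\notin U+U'$.

(ii) Any two distinct pieces are orthogonal. If their indices $i$ differ, sum over $\iota$. If they come from different members of one $\mathcal T_i$, use (i). Otherwise their supports are disjoint or equal. In the latter case $\xi-\xi'\notin U^\perp$, and the sum over $w$ vanishes.

Put $\lambda=n/(p|R|)$. Over a cell $C$ of type $U$ there are $m(U)n/p=\lambda\,m(U)|R|$ sheets of each colour. For each colour, match them bijectively with the pairs $(d,j)$ such that $C\in\pi_d$ and $j\in[\lambda]$.

Each triple $(k,d,j)$ now owns one sheet of colour $k$ over every cell of $\pi_d$. It therefore owns $|R|$ pieces $e_1,\dots,e_{|R|}$, whose supports partition the columns. The function $B(d,x)$ has a constant value $g_y\in H$ on the support of $e_y$. Let $A'$ be a Hadamard matrix over $P$ of order $|R|$. For $y'\in[|R|]$, define row $(k,d,(j,y'))$ of $F$ to be
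$$\sum_yA'(y',y)\,g_y\,e_y .$$

The index $z=(j,y')$ takes $\lambda|R|=n/p$ values. The matrix $F$ is full and satisfies (C1). Rows from different triples $(k,d,j)$ use different pieces, so they are orthogonal by (ii). Rows from the same triple are orthogonal because $A'$ is Hadamard and the pieces have supports of equal size. Finally, the pieces take scalar values in $\mathcal R_\psi$, so (i) gives (C2). ∎

**Lemma 7.2.** *With $n$ as in Lemma 7.1, there is an $(n,n^{e+1})$-comb for some $e\geq1$.*

*Proof.* The Kronecker product of an $(a,b)$-comb and an $(a',b')$-comb is an $(aa',bb')$-comb. So there is an $(a,b)$-comb $F$ with $a=p^e\ge n^2$ and $ab=n^e$.

Write $a=un+v$ with $0\le v<n$. Call $v$ of the colours *special*, and divide the others into $n$ groups of size $u$. For $k\in[a]$ and $i\in[n]$, put $\kappa(k,i)=i$ if $k$ is special. Otherwise let $\kappa(k,i)$ be the number of the group containing $k$.

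Choose $\beta:[a]\times[n^2]\to[n]$ as follows. For special $k$, put $\beta(k,j)=1$. On the $un^2=an-vn$ pairs $(k,j)$ belonging to one group, let $\beta$ take the value $1$ exactly $a-vn$ times, and every other value exactly $a$ times. Then each value of $(\kappa(k,i),\beta(k,j))$ is taken by exactly $an$ triples $(k,i,j)$. For $\beta=1$ the count is $(a-vn)n+vn^2$.

Let $A,A'$ be Hadamard matrices over $P$ of orders $n,n^2$. Let $B_1$ be a Hadamard matrix over $G$ of order $n$, with its columns multiplied on the right so that the first row is all $1$. Define
$$F'(k,d,z,i,j;\;x,y,s,w)=F(k,d,z;x,s)\,B_1(\beta(k,j),y)\,A(i,y)\,A'(j,w).$$
The new colour is $\kappa$. The new $d$, $x$ and $s$ are $(d,\beta)$, $(x,y)$ and $(s,w)$. There are $b\cdot an=n^{e+1}$ rows for each $(\kappa,d,\beta)$, and (C1) holds with $B\otimes B_1$.

Rows with different $j$ are orthogonal by summing over $w$. Rows with different $k$ are orthogonal by (C2) for $F$. If $k$ and $j$ both agree, the factors $B_1$ cancel, and orthogonality follows from that of $F$ and $A$.

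For (C2), take two rows with different $\kappa$. If their values of $k$ differ, sum over $x$. Otherwise $k$ is special and their values of $i$ differ. Both factors $B_1$ then equal $1$, and the sum over $y$ vanishes. ∎

**Lemma 7.3.** *Let $b\in\mathcal O(G)$. If there are an $(a_1,b)$-comb and an $(a_2,b)$-comb, then there is an $(a_1a_2,b)$-comb.*

*Proof.* Call the combs $F_1,F_2$, and let $B_1$ be a Hadamard matrix over $G$ of order $b$. Write the second column index of $F_2$ as $(y,s_2)\in[b]\times[a_2]$. Consider the matrix with entries
$$F_2(k_2,d_2,z_2;\,x_2,(y,s_2))\;B_1(z_1,y)\;F_1(k_1,d_1,z_1;\,x_1,s_1).$$
Index it by $k=(k_1,k_2)$, $d=(d_2,z_1,d_1)$, $z=z_2$, $x=(x_2,y,x_1)$ and $s=(s_1,s_2)$.

Modulo $P$, the entries are those of a Kronecker product of three Hadamard matrices, which gives (C1). In the inner product of two rows, the sum over $(x_1,s_1)$ vanishes unless their indices $(k_1,d_1,z_1)$ agree. In that case the factors $B_1$ cancel, and the orthogonality of $F_2$ applies. For (C2), sum over an $x_i$ for which the colours $k_i$ differ. ∎

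Applying Lemma 7.3 repeatedly to $e+1$ copies of the comb from Lemma 7.2 gives an $(N,N)$-comb, where $N=n^{e+1}\in\mathcal O(G)$. The next lemma therefore completes the proof of Theorem 2.

**Lemma 7.4.** *If there is an $(N,N)$-comb with $N\in\mathcal O(G)$, then there is a Hadamard matrix over $H$.*

*Proof.* Let $F$ be the comb, and let $F_k$ be its submatrix of rows of colour $k$. Put $\Pi_k=F_k^*F_k/(|R|N^2)$, so that $\sum_k\Pi_k=I$.

Fix $s$ and $g\in H$. Let $Y$ be the diagonal matrix with entry $g$ at the positions $(x,s)$, $x\in R$, and zero elsewhere. By (C2), $\Pi_kY\Pi_{\bar k}=0$ for $k\ne\bar k$. Hence $\Pi_kY=\Pi_kY\Pi_k=Y\Pi_k$. Letting $s$ and $g$ vary, we conclude:

**(C3)** The entry $\Pi_k\big((x,s),(\bar x,\bar s)\big)$ is zero if $s\ne\bar s$, and it is always central in $\mathcal R_\psi$.

Let $B_1,B_2$ be Hadamard matrices over $G$ of orders $N,N^2$. Define a full square matrix $M$ over $H$, with rows $(k,d,z,x',s')$ and columns $(x,s,k',d',z')$, by giving it the entries
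$$B_1(z,k')\;F(k,d,z;x,s)\;B_2(s',s)\;F(k',d',z';x',s')^{-1}\;B_1(k,z').$$

By (C1), this entry is congruent modulo $P$ to
$$B_1(z,k')\,B(d,x)\,B_2(s',s)\,B^*(x',d')\,B_1(k,z').$$
Each row variable and each column variable occurs exactly once here. So the reduction of $M$ is $B_1\otimes B\otimes B_2\otimes B^*\otimes B_1$, which is Hadamard over $G$.

It remains to show that $M$ is $P$-orthogonal. Consider the inner product of distinct rows $(k,d,z,x',s')$ and $(\bar k,\bar d,\bar z,\bar x',\bar s')$.

1. If $k\ne\bar k$, the sum over $x$ vanishes by (C2). So assume $k=\bar k$. The factors $B_1(k,z')$ then cancel.
2. Summing the innermost factors over $(d',z')$ gives $|R|N^2\,\Pi_{k'}\big((x',s'),(\bar x',\bar s')\big)$. By (C3), this is zero unless $s'=\bar s'$. If $s'=\bar s'$, it is central and independent of $(x,s)$, and the factors $B_2(s',s)$ cancel.
3. The sum over $(x,s)$ now vanishes unless $(d,z)=(\bar d,\bar z)$, because $F$ is $P$-orthogonal. In that case it gives the scalar $|R|N^2$, and the factors $B_1(z,k')$ cancel.
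4. The two rows now differ only in that $x'\ne\bar x'$. What remains is a multiple of $\sum_{k'}\Pi_{k'}\big((x',s'),(\bar x',s')\big)$. This is an off-diagonal entry of $I$, so it is zero.

Thus $M$ is Hadamard over $H$. ∎

## 8. Remarks

By Lemma 4.1, the order of the matrix in Theorem 1 can be made divisible by any prescribed integer. The orders produced by the proof are enormous, and the least order of a generalized Hadamard matrix over $\mathbb Z_6$ remains unknown. In particular, the theorem says nothing about the case $n=|G|$, which would give a projective plane.

The construction does not provide a regular automorphism group, so it does not settle the corresponding problem for relative difference sets. The centrality of $P$ is used throughout §7, and we leave open whether groups such as $S_3$ and $A_5$ admit generalized Hadamard matrices.
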